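\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\title{Rigidity of harmonic measure near hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjectures of Sullivan and Kaimanovich in a neighborhood of every closed real hyperbolic manifold of dimension at least three. Unless a metric in this neighborhood has constant curvature, its harmonic measure at infinity is singular with respect to both the visibility measure and the Patterson--Sullivan measure. The first variations of the three measure classes commute with the conformal group of the sphere at infinity. We show that on each eigenspace they are multiples of one universal map, and compute the multiples by a spectrum generating recursion. They turn out to be strictly ordered, which gives the rigidity together with a stability estimate.
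\end{abstract}

\maketitle

\section{Introduction}

The ideal boundary of the universal cover of a closed negatively curved manifold carries three natural measure classes. The visibility class is obtained by choosing a direction at random, the Patterson--Sullivan class by counting orbit points, and the harmonic class by running Brownian motion. They coincide on a locally symmetric space, and it is expected that otherwise no two of them do. For the first two classes this is Katok's entropy conjecture \cite{Ka1}. For the harmonic and visibility classes it is Sullivan's conjecture \cite{Su}. For the harmonic and Patterson--Sullivan classes it is usually attached to the name of Kaimanovich (see \cite{Kai,Le2}). On surfaces all three statements are theorems of Katok and Ledrappier \cite{Ka1,Ka2,Le2}.

Our main result, Theorem \ref{main}, settles the local form of the two conjectures on harmonic measure at real hyperbolic metrics, in every dimension $n\geq3$. A metric $C^{3n+23}$-close to a hyperbolic one either has constant curvature, or its three measure classes are pairwise singular. The theorem rests on Theorem \ref{universal}, which identifies the first variation of each class with the X-ray transform composed with an explicit function of the Laplacian. The result is local, and we do not prove the conjectures for arbitrary negatively curved metrics.

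As applications we show that near a hyperbolic metric the inequality between stochastic entropy, drift and volume entropy is strict, and that the Green's function has no uniform exponential rate of decay, unless the curvature is constant (Corollary \ref{entropy}). Corollary \ref{pinching} restates the main result in terms of curvature pinching.

For harmonic measure in dimension $n\geq3$, rigidity was known under a much stronger hypothesis, namely that the measures themselves agree at every base point. The manifold is then asymptotically harmonic \cite{Le2,Yu}, and hence locally symmetric \cite{FL,BFL,BCG}. Ledrappier and Shu \cite{LS} proved that the drift and the stochastic entropy are differentiable in the metric and critical at locally symmetric metrics. We know of no earlier local rigidity theorem that assumes only equality of the measure classes. The closest work concerns Katok's conjecture. Flaminio \cite{Fl} proved it along curves through a real hyperbolic metric, and Humbert \cite{Hu} proved it in a neighborhood of real and complex hyperbolic metrics. That pair of classes is included below because it costs nothing, but the result for it is Humbert's. Its linearization is a differential operator, whereas the linearization of harmonic measure involves the metric on the whole universal cover.

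The statement of Theorem \ref{universal} is modeled on a result of M\o{}ller and \O{}rsted \cite{MO}. They observed that the Hessian of a conformal functional at the round sphere is an intertwining operator. Once the range of the Ahlfors operator is removed, it is therefore a multiple of a universal operator, whose spectrum is generated by a two-term recursion as in \cite{BOO}. Here the same group acts on hyperbolic space, and the universal object is the X-ray transform. The passage from a linear estimate to nonlinear rigidity, by gauge fixing and interpolation, follows Guillarmou and Lefeuvre \cite{GL} and \cite{GKL}, as does \cite{Hu}.

\section{Measure classes at infinity and their periods}

Let $M=\Gamma\backslash\HH$ be a closed manifold of dimension $n\geq3$, with a metric $g_0$ of curvature $-1$. Norms and derivatives refer to $g_0$ unless marked otherwise, and $\Delta=\nabla^i\nabla_i$. A smooth negatively curved metric $g$ on $M$ lifts to a metric bi-Lipschitz to $g_0$, so the two lifts have the same compactification $\HH\cup S^{n-1}$. Each $\gamma\in\Gamma\setminus\{1\}$ has attracting and repelling fixed points $\gamma^\pm$, a $g$-axis, and a translation length $\ell_g(\gamma)$. We write $\ell=\ell_{g_0}$, and $v_g$ for the volume entropy.

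By Anderson and Schoen \cite{AS}, for each $\xi\in S^{n-1}$ there is, up to a constant factor, exactly one positive $g$-harmonic function $K_\xi$ which tends to zero at all other boundary points. This is the Martin kernel. Let $U$ be the unstable solution of the Riccati equation $U'+U^2+R_g(\cdot,\dot c)\dot c=0$ along the $g$-axis $c$ of $\gamma$. The \emph{periods} of the Patterson--Sullivan, harmonic and visibility classes are
\[
\cB_g(\gamma)=v_g\ell_g(\gamma),\qquad
\cH_g(\gamma)=\log\frac{K_{\gamma^+}(\gamma x)}{K_{\gamma^+}(x)},\qquad
\cV_g(\gamma)=\int_0^{\ell_g(\gamma)}\tr U .
\]
They do not change when $g$ is scaled or pulled back by a diffeomorphism isotopic to the identity. At $g_0$ all three equal $(n-1)\ell$. We use the following standard fact.

\begin{theorem}[\cite{Le1,Ha,Kai}; see the survey \cite{Le3}]\label{gibbs}
Any two of the three measure classes are either equal or mutually singular. If they are equal, then their periods agree for all $\gamma$.
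\end{theorem}

For a symmetric two-tensor $F$ on $M$, the X-ray transform is
\[
IF(\gamma)=\int_0^{\ell(\gamma)}F(\dot c,\dot c)\,dt,
\]
where $c$ is the $g_0$-axis of $\gamma$. It vanishes on Lie derivatives $L_Xg_0$.

The Ahlfors operator $SX=L_Xg_0-\frac2n(\dv X)g_0$ has injective symbol, and it has no kernel because $\Ric<0$. Hence every symmetric two-tensor has a unique decomposition
\begin{equation}\label{york}
h=\phi g_0+k+L_Xg_0,\qquad \tr k=0,\quad\dv k=0.
\end{equation}
It also has a unique decomposition $h=h^s+L_{X'}g_0$ with $\dv h^s=0$. Both are given by pseudodifferential projections of order zero, which map $h^s$ and $\phi g_0+k$ to each other. So in every Sobolev norm
\begin{equation}\label{equiv}
C^{-1}\|h^s\|_{H^q}\leq\|\phi\|_{H^q}+\|k\|_{H^q}\leq C\|h^s\|_{H^q}.
\end{equation}
The operator $\nabla^*\nabla$ preserves the trace- and divergence-free tensors. On these, the Weitzenb\"ock formula reads
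\[
\|\nabla k\|^2-n\|k\|^2=\tfrac12\|\nabla_ik_{jl}-\nabla_jk_{il}\|^2,
\]
so that
\begin{equation}\label{koiso}
\nabla^*\nabla-2\geq n-2>0.
\end{equation}

Given $\gamma$, we write points of the hyperboloid as $(\cosh r\cosh t,\cosh r\sinh t,y)$, with $y\in\mathbb R^{n-1}$ and $|y|=\sinh r$. Here $r$ is the distance to the axis, and $\gamma$ sends $t$ to $t+\ell(\gamma)$. The volume element is $\cosh r\sinh^{n-2}r\,dt\,dr\,d\omega$, with $\omega\in S^{n-2}$. The linear functions $Y_\pm=e^{\mp t}\cosh r$ satisfy
\[
\nabla^2Y_\pm=Y_\pm g_0,\qquad|\nabla Y_\pm|=Y_\pm,
\]
and $P_\pm=Y_\pm^{1-n}$ are the Martin kernels of $g_0$ at $\gamma^\pm$. We put $C_\gamma=\langle\gamma\rangle\backslash\HH$ and
\[
Z_\sigma=\frac1{\ell(\gamma)}\int_{C_\gamma}\cosh^{-2\sigma}r,\qquad 2\sigma>n-1.
\]
This number does not depend on $\gamma$.

\section{The first variation of the periods}

Let $\dot E(h)$ be the linearization at $g_0$ of $E_g=\Ric_g+(n-1)g$. Let $T_\gamma$ be the symmetrization of
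\[
dP_+\otimes dP_--\tfrac12\langle dP_+,dP_-\rangle g_0 .
\]
This tensor is $\gamma$-invariant and of size $O(\cosh^{-2(n-1)}r)$. It is divergence-free because $P_\pm$ are harmonic. Define
\begin{equation}\label{variations}
\begin{gathered}
\dot\cB(h)=\tfrac{n-1}2Ih,\qquad
\dot\cV(h)=\tfrac{n-1}2Ih-\tfrac12I\dot E(h),\\
\dot\cH(h)(\gamma)=-\frac1{2(n-1)Z_n}\int_{C_\gamma}\langle h,T_\gamma\rangle .
\end{gathered}
\end{equation}
All three vanish on Lie derivatives. The following expansions are uniform in $\gamma$, which is essential later.

\begin{proposition}\label{expansion}
Let $g=g_0+h$ with $\eps=\|h\|_{C^3}$ sufficiently small. Then, with constants depending only on $n$,
\begin{align*}
\cB_g&=v_g\ell+\dot\cB(h)+O(\eps^2\ell),\\
\cV_g&=(n-1)\ell+\dot\cV(h)+O(\eps^2\ell),\\
\cH_g&=(n-1)\ell+\dot\cH(h)+O(\eps^2\ell).
\end{align*}
\end{proposition}

The first two are essentially known \cite{Fl,GL,Hu}, and we include the short argument.

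\begin{proof}[Proof for $\cB$ and $\cV$]
Parametrize the $g$-axis $c$ by $g_0$-arclength $s$. Its $g_0$-geodesic curvature is $O(\eps)$. Its component $y$ is therefore a bounded solution of $y''-y=O(\eps\sqrt{1+|y|^2})$. Convolution with $\frac12e^{-|s|}$ gives $|y|+|y'|=O(\eps)$, and hence $dt/ds=1+O(\eps^2)$. It follows that
\[
\int_cF(c',c')\,ds=IF+O(\eps\|F\|_{C^1}\ell)
\]
for every tensor $F$, and that
\[
\ell_g=\int_c\sqrt{1+h(c',c')}\,ds=\ell+\tfrac12Ih+O(\eps^2\ell).
\]
Since $v_g=n-1+O(\eps)$, this gives the formula for $\cB$.

Riccati comparison gives $U=\mathrm{Id}+O(\eps)$, so $\tr U^2=2\tr U-(n-1)+O(\eps^2)$. Integrating the trace of the Riccati equation over a period, we get
\[
\cV_g=(n-1)\ell_g-\tfrac12\int_cE_g(c',c')\,ds+O(\eps^2\ell).
\]
Finally $E_g=\dot E(h)+O(\eps^2)$ and $\|\dot E(h)\|_{C^1}=O(\eps)$.
\end{proof}

For $\cH$ we construct the Martin kernel by perturbation. Put $P=P_+$ and
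\[
\mathcal Aw=P^{-1}\Delta(Pw)=\Delta w+2\langle d\log P,dw\rangle .
\]
H\"older norms on $\HH$ are uniform norms over unit balls, with exponent $\alpha=1/2$.

\begin{lemma}\label{solve}
There is a linear map $\mathcal R$ from $C^\alpha$ functions on $\HH$ to closed $C^{1,\alpha}$ one-forms, with norm bounded in terms of $n$, such that $\mathcal Rf=dw$ with $\mathcal Aw=f$. It commutes with $\gamma$. If $f$ is $\gamma$-invariant, then
\begin{equation}\label{period}
w\circ\gamma-w=\frac1{2(n-1)Z_n}\int_{C_\gamma}fP_+P_- .
\end{equation}
\end{lemma}

\begin{proof}
The Green's function of $\HH$ is $\mathcal G=|S^{n-1}|^{-1}\int_\rho^\infty\sinh^{1-n}$, where $\rho=d(x,x')$. Set $\mathcal G^P(x,x')=\mathcal G\,P(x')/P(x)$ and
\[
\mathcal Rf(x)=-\int_{\HH}d_x\mathcal G^P(x,x')f(x')\,dx' .
\]
Let $\theta$ be the angle at $x$ between $x'$ and $\gamma^+$. For $\rho\geq1$ we have $\mathcal G\leq Ce^{-(n-1)\rho}$ and $-\mathcal G'/\mathcal G=n-1+O(e^{-2\rho})$. Also $\nabla\log P$ has length $n-1$ and points to $\gamma^+$. Hence
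\[
|d_x\log\mathcal G^P|\leq C(\theta+e^{-2\rho}).
\]
Moreover,
\[
\frac{P(x')}{P(x)}=(\cosh\rho-\sinh\rho\cos\theta)^{1-n}\leq C(e^{-\rho}+e^\rho\theta^2)^{1-n}.
\]
Substituting $\theta=e^{-\rho}\tau$ and using $n\geq3$, we find that the integral of $|d_x\mathcal G^P|$ over the sphere of radius $\rho$ is $O(e^{-\rho})$. The singularity at $\rho=0$ is integrable. So $\mathcal R$ is bounded on $L^\infty$.

For compactly supported $f$ we have $\mathcal Rf=dw$ with $w=-\int\mathcal G^Pf$, and $\mathcal Aw=f$. For bounded $f$, cutoffs and dominated convergence show that $\mathcal Rf=dw$ for a Lipschitz weak solution of $\mathcal Aw=f$. Interior Schauder estimates, applied to $w-w(x)$ near each $x$, give the $C^{1,\alpha}$ bound. The kernel is $\gamma$-invariant, so $\mathcal R$ commutes with $\gamma$.

If $f$ is invariant, then $w\circ\gamma-w$ is constant. The vector field
\[
J=P_-\nabla P_+-P_+\nabla P_-=2(n-1)\cosh^{-2(n-1)}r\;\nabla t
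\]
is invariant and divergence-free, and its flux through $\{t=0\}$ is $2(n-1)Z_n$. Integrate the identity
\[
P_+P_-\,\mathcal Aw=\dv(P_+P_-\nabla w+wJ)
\]
over $0<t<\ell(\gamma)$. The boundary term at large $r$ is $O(re^{-(n-1)r})$, and the two remaining faces give (\ref{period}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{expansion} for $\cH$]
The linearization of the Laplacian is
\[
\dot\Delta u=-\dv(h\nabla u)+\tfrac12\langle d\tr h,du\rangle .
\]
For $\eta=dw$ we have
\[
\frac{\Delta_g(Pe^w)}{Pe^w}=\dv_g(d\log P+\eta)+|d\log P+\eta|_g^2
=\mathcal Aw+\frac{\dot\Delta P}P+Q(h,\eta).
\]
Here $Q$ is a smooth expression that vanishes to second order in $(h,\nabla h,\eta,\nabla\eta)$. Its coefficients involve only $d\log P$ and $\nabla d\log P$, which are bounded together with their derivatives. Thus for $\|\eta\|_{C^{1,\alpha}}\leq C\eps$ we have $\|Q\|_{C^\alpha}=O(\eps^2)$, and $Q$ is Lipschitz in $\eta$ with constant $O(\eps)$.

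By the contraction principle, the equation $\eta=-\mathcal R\big(\dot\Delta P/P+Q(h,\eta)\big)$ has a solution among $\gamma$-invariant closed one-forms, and
\[
\eta=-\mathcal R(\dot\Delta P/P)+O(\eps^2),\qquad \eta=O(\eps).
\]
The function $Pe^w$ is then positive and $g$-harmonic. Use the upper half-space with $\gamma^+=\infty$ and height $z$, so that $P$ is a multiple of $z^{n-1}$. Since $|dw|\leq\frac12$, we have $Pe^w=O(z^{n-3/2})$ near each finite boundary point. So $Pe^w$ is the Martin kernel $K_{\gamma^+}$.

Therefore $\cH_g(\gamma)$ equals $(n-1)\ell(\gamma)$ plus the integral of $\eta$ over one period of the axis. By (\ref{period}),
\[
\cH_g(\gamma)=(n-1)\ell(\gamma)-\frac1{2(n-1)Z_n}\int_{C_\gamma}P_-\dot\Delta P_++O(\eps^2\ell(\gamma)).
\]
Integration by parts turns the integral into $\int_{C_\gamma}\langle h,T_\gamma\rangle$.
\end{proof}

\section{The conformal group, and the universal form of the variations}

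Each map in (\ref{variations}) integrates $h$ against a kernel built from the ordered pair $(\gamma^-,\gamma^+)$ alone. These maps therefore intertwine the actions of the conformal group of $S^{n-1}$ on tensors and on functions of geodesics. As in \cite{MO}, one expects them to be proportional on each irreducible piece. The next lemma proves this and finds the constants at the same time, by stepping in the weight $\sigma$.

For $2\sigma>n-1$ and $\lambda\geq0$ put
\begin{equation}\label{product}
c_\sigma=2\sigma(2\sigma-n+1),\qquad
G_\sigma(\lambda)=\prod_{j=0}^\infty\Big(1+\frac\lambda{c_{\sigma+j}}\Big)^{-1}\in(0,1].
\end{equation}

\begin{lemma}[Spectrum generating relation]\label{ladder}
Let $u$ be a smooth function on $C_\gamma$ with $-\Delta u=\lambda u$ and $\lambda\geq0$. Suppose that $|u|+|du|\leq C\cosh^{2a}r$, where $a\geq0$ and $2(\sigma-a)>n-1$. Then
\[
\frac1{Z_\sigma}\int_{C_\gamma}u\cosh^{-2\sigma}r=G_\sigma(\lambda)\int_0^{\ell(\gamma)}u|_{r=0}\,dt .
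\]
Moreover $Z_{n-1}=2Z_n$.
\end{lemma}

\begin{proof}
On functions of $r$ we have $\Delta=\partial_r^2+(\tanh r+(n-2)\coth r)\partial_r$. Hence
\[
\Delta\cosh^{-2\sigma}r=c_\sigma\cosh^{-2\sigma}r-4\sigma^2\cosh^{-2\sigma-2}r .
\]
The growth assumption justifies Green's formula, which gives
\[
4\sigma^2\int_{C_\gamma}u\cosh^{-2\sigma-2}r=(c_\sigma+\lambda)\int_{C_\gamma}u\cosh^{-2\sigma}r .
\]
Taking $u=1$ we get $4\sigma^2Z_{\sigma+1}=c_\sigma Z_\sigma$, and in particular $Z_{n-1}=2Z_n$. So the left side $A_\sigma$ of the asserted identity satisfies
\[
A_{\sigma+1}=(1+\lambda/c_\sigma)A_\sigma .
\]
As $j\to\infty$, the measures $Z_{\sigma+j}^{-1}\cosh^{-2(\sigma+j)}r$ concentrate on the axis and converge to $dt$. Thus $A_{\sigma+j}\to\int u|_{r=0}\,dt$, and the lemma follows.
\end{proof}

We apply this to the two kinds of tensors in (\ref{york}). First let $h=\phi g_0$ with $-\Delta\phi=\lambda\phi$. Then
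\[
\dot E(h)=-\tfrac{n-2}2\nabla^2\phi+\big(\tfrac\lambda2+n-1\big)\phi g_0,
\]
and $I\nabla^2\phi=0$. So $\dot\cV(h)=-\frac\lambda4Ih$. Since $P_\pm$ are harmonic,
\[
\langle h,T_\gamma\rangle=-\tfrac{n-2}4\,\phi\,\Delta(P_+P_-),\qquad P_+P_-=\cosh^{-2(n-1)}r .
\]
Green's formula and Lemma \ref{ladder}, with $\sigma=n-1$ and $a=0$, give
\[
\dot\cH(h)=-\frac{(n-2)\lambda}4\cdot\frac{Z_{n-1}}{2(n-1)Z_n}\,G_{n-1}(\lambda)\,Ih
=-\frac{n-2}{4(n-1)}\,\lambda G_{n-1}(\lambda)\,Ih .
\]

Next let $k$ be trace- and divergence-free, with $(\nabla^*\nabla-2)k=\lambda k$. Then $\dot E(k)=\frac\lambda2k$, so $\dot\cV(k)=(\frac{n-1}2-\frac\lambda4)Ik$. To compute $\dot\cH(k)$ we reduce to the scalar case by a standard contraction. Put
\[
u=k(\nabla Y_+,\nabla Y_-).
\]
This function is $\gamma$-invariant, and $|u|+|du|\leq C\cosh^2r$. On the axis it equals $-k(\dot c,\dot c)$. From $\nabla^2Y_\pm=Y_\pm g_0$ we get $\Delta\nabla Y_\pm=\nabla Y_\pm$. The cross terms in $\Delta u$ are multiples of $\dv k$ and $\tr k$, so
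\[
\Delta u=(\Delta k)(\nabla Y_+,\nabla Y_-)+2u=-\lambda u .
\]
Also $\langle k,T_\gamma\rangle=(n-1)^2u\cosh^{-2n}r$. Lemma \ref{ladder}, with $\sigma=n$ and $a=1$, gives
\[
\dot\cH(k)=\tfrac{n-1}2G_n(\lambda)\,Ik .
\]

The maps (\ref{variations}) are continuous on $C^2$ for each $\gamma$, and eigenfunction expansions of smooth tensors converge in $C^2$. This proves the following theorem.

\begin{theorem}[The first variation is universal]\label{universal}
Let $h$ be smooth and decomposed as in (\ref{york}). For $\Phi\in\{\cB,\cH,\cV\}$,
\[
\dot\Phi(h)=I\Big(\big(a_\Phi(-\Delta)\phi\big)g_0+b_\Phi(\nabla^*\nabla-2)k\Big),
\]
where
\begin{align*}
a_\cB(\lambda)&=\frac{n-1}2, & b_\cB(\lambda)&=\frac{n-1}2,\\
a_\cH(\lambda)&=-\frac{n-2}{4(n-1)}\,\lambda G_{n-1}(\lambda), & b_\cH(\lambda)&=\frac{n-1}2\,G_n(\lambda),\\
a_\cV(\lambda)&=-\frac\lambda4, & b_\cV(\lambda)&=\frac{n-1}2-\frac\lambda4 .
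\end{align*}
\end{theorem}

It remains to compare the constants. The harmonic class lies strictly between the other two.

\begin{proposition}\label{order}
For $\lambda\geq0$,
\begin{align*}
a_\cB-a_\cH&\geq\frac{n-1}2, & b_\cB-b_\cH&\geq\frac{n-1}2\cdot\frac\lambda{\lambda+2n(n+1)},\\
a_\cH-a_\cV&\geq\frac\lambda{4(n-1)}, & b_\cH-b_\cV&\geq\frac\lambda{4n}.
\end{align*}
\end{proposition}

\begin{proof}
The inequalities on the left follow from $0<G_{n-1}\leq1$. The first one on the right follows by keeping only the first factor in (\ref{product}), since $c_n=2n(n+1)$. For the last one,
\[
1-G_n(\lambda)\leq\sum_{j\geq0}\frac\lambda{2(n+j)(n+1+2j)}
\leq\frac\lambda2\sum_{j\geq0}\frac1{(n+j)(n+j+1)}=\frac\lambda{2n}.
\]
Hence $b_\cH-b_\cV=\frac\lambda4-\frac{n-1}2(1-G_n)\geq\frac\lambda4\big(1-\frac{n-1}n\big)$.
\end{proof}

\begin{remark}
(1) If $\lambda=s(n-1-s)$, then
\[
G_\sigma(\lambda)=\frac{\Gamma(\sigma-\frac s2)\,\Gamma(\sigma-\frac{n-1-s}2)}{\Gamma(\sigma)\,\Gamma(\sigma-\frac{n-1}2)} .
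\]
Gamma factors of this kind are familiar from the relation between Wigner and Patterson--Sullivan distributions \cite{AZ}.

(2) The three functions $b_\Phi$ agree at $\lambda=0$, which corresponds to infinitesimal Einstein deformations. By (\ref{koiso}) this value does not occur for $n\geq3$. For $n=2$ it does occur, and gives the tangent space to Teichm\"uller space.
\end{remark}

\section{Local rigidity}

Regard a symmetric two-tensor $F$ as the function $e\mapsto F(e,e)$ on the unit tangent bundle. Let $\Var(F)$ be its asymptotic variance for the geodesic flow of $g_0$ and the Liouville measure. We need three known results.
\begin{itemize}
\item[(A)] The topological pressure $\mathrm{Pr}$ is real analytic on $C^{\alpha}(SM)$. At zero its value is $n-1$, its first derivative is the Liouville mean, and its second derivative is $\Var$ \cite{PP,Co}. Measures on closed orbits are weakly dense among invariant probability measures \cite{Si}.
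\item[(B)] If $\int_M\tr F=0$, then $\|F^s\|_{H^{-1/2}}^2\leq C\Var(F)$ \cite[\S2]{GKL}.
\item[(C)] Let $m\geq2$. If $g$ is close to $g_0$ in $C^{m,\alpha}$, there is a diffeomorphism $\psi$ isotopic to the identity such that $\psi^*g-g_0$ is divergence-free and small in $C^{m,\alpha}$ (\cite{Eb}, \cite[\S2]{GKL}). If $g$ is smooth, so is $\psi$, by elliptic regularity.
\end{itemize}

The next estimate is of the type proved in \cite{GL,GoL}.

\begin{lemma}\label{livsic}
Let $F$ be smooth with $\int_M\tr F=0$. Suppose that $|IF-a\ell|\leq\delta\ell$ on $\Gamma\setminus\{1\}$, for some $a\in\mathbb R$. Then
\[
\|F^s\|_{H^{-1/2}}^2\leq C\,\delta^{1/2}\,\|F\|_{C^1}^{3/2}.
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $\|F\|_{C^1}=1$, and then it suffices to treat $0<\delta\leq1$. By (A), $|\int F\,d\mu-a|\leq\delta$ for every invariant probability measure $\mu$. The Liouville mean of $F$ is zero, so $|a|\leq\delta$ and $|\int F\,d\mu|\leq2\delta$. For $0<\tau\leq\tau_0$, with $\tau_0$ independent of $F$, Taylor's formula and the variational principle give
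\[
\tfrac12\tau^2\Var(F)-C\tau^3\leq\mathrm{Pr}(\tau F)-(n-1)\leq2\tau\delta .
\]
Take $\tau=\tau_0\delta^{1/2}$ and apply (B).
\end{proof}

For distinct $\Phi,\Psi\in\{\cB,\cH,\cV\}$ put
\[
\delta_{\Phi\Psi}(g)=\sup_{\gamma\neq1}\frac{|\Phi_g(\gamma)-\Psi_g(\gamma)|}{\ell(\gamma)} .
\]

\begin{theorem}[Local rigidity of harmonic measure]\label{main}
Let $(M^n,g_0)$ be a closed hyperbolic manifold with $n\geq3$, and let $N=3n+23$. There are $\eps_0,C>0$ with the following property. For every smooth metric $g$ with $\|g-g_0\|_{C^N}<\eps_0$, there are a constant $c>0$ and a diffeomorphism $\psi$ isotopic to the identity such that
\[
\|c\,\psi^*g-g_0\|_{H^{-1/2}}\leq C\,\delta_{\Phi\Psi}(g)^{5/8}
\]
for all distinct $\Phi,\Psi\in\{\cB,\cH,\cV\}$.

In particular, either $g$ has constant curvature, or its harmonic, visibility and Patterson--Sullivan classes are pairwise mutually singular.
\end{theorem}

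\begin{proof}
Choose $\psi$ by (C) with $m=N-1$, and choose $c$ so that $h=c\,\psi^*g-g_0$ satisfies $\int_M\tr h=0$. Then $h$ is divergence-free and small in $C^{N-1}$, and the periods are unchanged. In the decomposition (\ref{york}) of $h$ we have $\int_M\phi=0$. Put
\[
F=\big((a_\Phi-a_\Psi)(-\Delta)\phi\big)g_0+(b_\Phi-b_\Psi)(\nabla^*\nabla-2)k .
\]
Then $\int_M\tr F=0$. Proposition \ref{expansion} and Theorem \ref{universal} give a constant $a$ such that
\[
|IF-a\ell|\leq\big(\delta+C\|h\|_{C^3}^2\big)\ell,\qquad\delta=\delta_{\Phi\Psi}(g).
\]

The spectrum of $-\Delta$ on functions of mean zero is bounded away from zero. By (\ref{koiso}), so is the spectrum of $\nabla^*\nabla-2$ on trace- and divergence-free tensors. By Proposition \ref{order}, both multipliers in the definition of $F$ are therefore bounded away from zero in absolute value. They are also $O(1+\lambda)$. Let $q=\frac n2+4$. Using (\ref{equiv}) for $h=h^s$ and for $F$, and Sobolev embedding, we obtain
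\[
\|h\|_{H^{-1/2}}\leq C\|F^s\|_{H^{-1/2}},\qquad
\|F\|_{C^1}+\|h\|_{C^3}\leq C\|h\|_{H^q}.
\]
Lemma \ref{livsic} now gives
\[
\|h\|_{H^{-1/2}}^2\leq C\delta^{1/2}\|h\|_{H^q}^{3/2}+C\|h\|_{H^q}^{5/2}.
\]

Let $q'=5q+2$, so that $q'\leq N-1$. By interpolation, $\|h\|_{H^q}\leq C\|h\|_{H^{-1/2}}^{4/5}\|h\|_{H^{q'}}^{1/5}$. Hence
\[
\|h\|_{H^{-1/2}}^2\leq C\delta^{1/2}\|h\|_{H^{-1/2}}^{6/5}\|h\|_{H^{q'}}^{3/10}
+C\|h\|_{H^{-1/2}}^2\|h\|_{H^{q'}}^{1/2}.
\]
For small $\eps_0$ the last term is absorbed on the left, and the estimate follows.

If two of the classes are not mutually singular, then $\delta_{\Phi\Psi}(g)=0$ for that pair, by Theorem \ref{gibbs}. In that case $c\,\psi^*g=g_0$.
\end{proof}

\begin{remark}
The quadratic form $h\mapsto\Var(F)$ plays here the role of the Hessian in \cite{MO}. On each non-constant eigenspace it is an explicit positive multiple of the universal form $\Var(h)$. For the pair $(\cB,\cV)$ it is, up to a factor, the Hessian of the difference between topological and Liouville entropy \cite{Fl}. The proof above does not require identifying it with a second derivative.
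\end{remark}

\section{Entropy, the Green's function and pinching}

Let $\alpha_g$ be the linear drift and $\beta_g$ the stochastic entropy of Brownian motion on the universal cover, and let $\mathcal G_g$ be the Green's function. One has $\beta_g\leq\alpha_gv_g$, with equality exactly when the harmonic and Patterson--Sullivan classes coincide \cite{Le2}.

\begin{corollary}\label{entropy}
Let $g$ be as in Theorem \ref{main}, and not of constant curvature. Then $\beta_g<\alpha_gv_g$. Moreover there is no constant $a$ for which $\log\mathcal G_g(x,x')+a\,d_g(x,x')$ is bounded on $\{d_g\geq1\}$.
\end{corollary}

\begin{proof}
The first claim is immediate. For the second, Ancona's inequality \cite{An} shows that $\mathcal G_g(x,\gamma^mx)$ is comparable to $K_{\gamma^+}(x)/K_{\gamma^+}(\gamma^mx)$ as $m\to\infty$, for $x$ on the axis of $\gamma$. If such an $a$ existed, we would therefore have $\cH_g=a\ell_g$. Normalize $g$ as in the proof of Theorem \ref{main}. Proposition \ref{expansion} then gives $a=n-1+O(\|h\|_{C^3})$. This is the only property of $v_g$ that was used, so the proof applies with $a$ in place of $v_g$ and with $\delta=0$. It shows that the curvature is constant.
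\end{proof}

\begin{corollary}\label{pinching}
Given $n\geq3$ and $D,\Lambda>0$, there is $\eps>0$ such that the following holds. Let $(M^n,g)$ be closed, with diameter at most $D$, sectional curvatures in $[-1-\eps,-1]$, and $|\nabla^jR|\leq\Lambda$ for $j\leq3n+23$. If two of its three measure classes coincide, then $g$ has constant curvature.
\end{corollary}

\begin{proof}
Take a sequence of counterexamples with $\eps\to0$. The Margulis lemma bounds their volumes from below. By Cheeger--Gromov compactness a subsequence converges in $C^{N}$, after pulling back by diffeomorphisms, to a closed hyperbolic manifold. This contradicts Theorem \ref{main}.
\end{proof}

\section{Further questions}

The neighborhood in Theorem \ref{main} depends on $M$, through the first eigenvalue of the Laplacian and the constants in (A)--(C). The constants in Propositions \ref{expansion} and \ref{order} depend only on $n$. It would be interesting to remove the diameter bound from Corollary \ref{pinching}, since the result would then cover pinched manifolds that carry no hyperbolic metric.

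We have also not treated complex, quaternionic or Cayley hyperbolic metrics. There the stabilizer of a geodesic is not transitive on its normal spheres, and $P_+P_-$ is not a function of the distance to the axis. The scalar recursion of Lemma \ref{ladder} would have to be replaced by one that involves a further variable.

\end{document}
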